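\documentclass[a4paper, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm, enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\mass}{\mathsf{m}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Strichartz estimates with optimal loss]{Strichartz estimates with optimal loss on ellipsoids of revolution and related compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The loss of derivatives in the $L^q_{t,x}$ Strichartz estimate for the Schr\"odinger equation is determined, up to the endpoint, on every closed, positively curved hypersurface of revolution of any dimension $n\ge2$, for $2\le q\le 2(n+2)/n$ and for $q\ge 6$. In the first range the loss is that of a Gaussian beam, and in the second it is that predicted by scaling. The upper bounds hold whenever the spectrum of the Laplacian is a smooth function of the highest weights of a compact group of microlocal symmetries. This includes all Berger spheres and all compact normal homogeneous spaces. On these manifolds, nonlinear Schr\"odinger equations of odd degree at least seven are locally well-posed in the whole subcritical range.
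\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Strichartz estimates}

Throughout, $(M,g)$ is a smooth, closed, connected Riemannian manifold of dimension $n\ge 2$, and $\Delta$ is its Laplacian. The problem considered here is to find the exponents $s$ for which
\begin{equation}\label{Str}
\|e^{it\Delta}f\|_{L^q([0,1]\times M)}\lesssim \|f\|_{H^s(M)} .
\end{equation}
Write
\[
\bar q_n:=\frac{2(n+2)}{n},\qquad \alpha(q):=\frac n2-\frac{n+2}{q},\qquad \sigma(q):=\frac{n-1}{2}\Big(\frac12-\frac1q\Big).
\]
Let $\bar q_n\le q<\infty$. On $\R^n$ the estimate \eqref{Str} holds with the scaling exponent $s=\alpha(q)$. Burq, G\'erard and Tzvetkov \cite{BGT04} proved that on any closed manifold it holds with $s=\alpha(q)+1/q$. The extra $1/q$ is the price of adding up estimates over time intervals whose length is the reciprocal of the frequency. How much of this price must really be paid depends on the geometry, and the answer is known for very few manifolds. In particular, it has been open for non-round ellipsoids of revolution.

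A \emph{simple sphere of revolution} is the sphere $S^n$ with a smooth metric of the form $\ud r^2+\varrho(r)^2g_{S^{n-1}}$, where the profile $\varrho$ has only one critical point and this is a non-degenerate maximum. Every closed hypersurface of revolution in $\R^{n+1}$ with positive curvature is of this type.

\begin{theorem}\label{revolution theorem}
Let $M$ be a simple sphere of revolution of dimension $n\ge2$. Then \eqref{Str} holds
\begin{enumerate}[i)]
\item for all $s>\sigma(q)$, if $2\le q\le \bar q_n$;
\item for all $s>\alpha(q)$, if $6\le q\le\infty$.
\end{enumerate}
\end{theorem}

Neither exponent can be lowered.

\begin{proposition}\label{sharpness proposition}
If \eqref{Str} holds on a simple sphere of revolution or on a Berger sphere, and $q\ge2$, then $s\ge\max\{\sigma(q),\alpha(q)\}$.
\end{proposition}

Thus at the admissible exponent $\bar q_n$ the optimal loss is $\frac{n-1}{2(n+2)}$, where \cite{BGT04} gives $\frac{n}{2(n+2)}$. For $q\ge 6$ the whole of the extra $1/q$ can be removed, up to the endpoint.

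Theorem~\ref{revolution theorem} is a special case of a result on manifolds whose spectrum is governed by a compact group. Let $K$ be a compact connected Lie group with Lie algebra $\fk$ and Cartan subalgebra $\ft$. Both are identified with their duals by means of an invariant inner product. Consider the following hypotheses.
\begin{itemize}
\item[H1)] There is a unitary representation $U$ of $K$ on $L^2(M)$, commuting with $\Delta$, such that $U(\exp X)=e^{-iA_X}$ for all $X\in\fk$, where $A_X$ is a classical pseudodifferential operator of order $1$.
\item[H2)] There are smooth real functions $H_1$, $H_2$ on $\ft\setminus\{0\}$, homogeneous of degrees $1$ and $2$ respectively, such that every eigenvalue of $-\Delta$ on the isotypic component of highest weight $\Lambda$ equals $F(\Lambda)+O(1)$. Here $F:=H_2+H_1$ and $F(0):=0$.
\end{itemize}
The group need not be abelian and need not act on $M$ itself. No condition is placed on the Hessian of $H_2$, on the multiplicities, or on the caustics of the geodesic flow. It is checked in \S\ref{examples section} that H1) and H2) hold for simple spheres of revolution, Zoll manifolds, Berger spheres and compact normal homogeneous spaces, such as flag and Stiefel manifolds.

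\begin{theorem}\label{general theorem}
Suppose that $M$ satisfies H1) and H2), and let $2\le q\le\infty$. Then \eqref{Str} holds for all $s>s(q)$, where
\[
s(q):=\begin{cases}
\sigma(q)&\text{if } 2\le q\le\bar q_n,\\
\alpha(q)+\frac{6-q}{4q}&\text{if }\bar q_n\le q\le 6,\\
\alpha(q)&\text{if } 6\le q\le\infty .
\end{cases}
\]
\end{theorem}

In the middle range this improves on \cite{BGT04} by $\frac12(\frac12-\frac1q)$ derivatives, but no claim of sharpness is made there.

\begin{corollary}\label{NLS corollary}
Suppose that $M$ satisfies H1) and H2), and let $k\ge3$ be an integer. Then $i\partial_tu+\Delta u=\pm|u|^{2k}u$ is locally well-posed in $H^s(M)$ for every $s$ larger than the scaling index $\frac n2-\frac1k$.
\end{corollary}

On a general manifold the corresponding condition is $s>\frac n2-\frac1{2k}$ \cite{BGT04}. A table of the previously known cases can be found in \cite{ZhangProducts}.

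Earlier improvements of \cite{BGT04} by a power of the frequency concern manifolds with an explicit arithmetic spectrum. Tori were treated by Bourgain \cite{Bourgain93} and Bourgain--Demeter \cite{BD}. Spheres and Zoll manifolds were studied in \cite{BGT04, BGT05, Herr}, and there Huang and Sogge \cite{HSZoll} found the optimal exponent for every $q\ge 2$. Zhang \cite{ZhangGroups, ZhangSymmetric} proved scale-invariant estimates for large $q$ on compact Lie groups and symmetric spaces. Under assumptions of negative or non-positive curvature, logarithmic gains were obtained in \cite{BlairHuangSogge, HSNonpositive}. Theorem~\ref{general theorem} adds nothing for tori or Zoll manifolds. Its point is that $F$ may be an arbitrary symbol, as it essentially is for a sphere of revolution, and that nothing needs to be known about the eigenfunctions. When $K$ is a torus, hypotheses such as H1) and H2) go back to Colin de Verdi\`ere \cite{CdV80}; see also the globally integrable systems of Bambusi and Langella \cite{BL}.

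\subsection{A weighted inequality for wave packets}\label{packets subsection}

Theorem~\ref{general theorem} will be deduced from a short-time inequality which holds on every manifold. Fix a large integer $N$. For small $h>0$ put
\[
\kappa:=h^{1/(2N+4)},\qquad \nu:=\kappa^N=h^{1/2}\kappa^{-2}.
\]
Implicit constants may depend on $N$, but the exponent $C$ in a factor $\kappa^{-C}$ never does. Such a factor is therefore at most $h^{-\varepsilon}$ once $N$ is large.

Let $L^2_h$ be the spectral subspace on which $1/2\le h\sqrt{-\Delta}\le2$, and let $V(\tau):=e^{ih\tau\Delta}$. Write $\Phi_\tau$ for the Hamiltonian flow of $p(x,\xi):=|\xi|_g^2$ and $\pi\colon T^*M\to M$ for the projection. The letter $d$ denotes both the distance on $M$ and a fixed Riemannian distance on $T^*M\setminus0$.

Let $\cZ$ be a maximal $\nu$-separated subset of $\Omega:=\{1/4\le|\xi|_g\le4\}$. For $z\in\cZ$ choose $a_z\in C_c^\infty(B(z,2\nu))$ with $\partial^\beta a_z=O(\nu^{-|\beta|})$ and $\sum_z a_z=1$ on $\Omega$. Set $\chi_z:=\mathrm{Op}_h(a_z)$, where $\mathrm{Op}_h$ is a fixed semiclassical quantisation with $\mathrm{Op}_h(1)=I$.

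\begin{theorem}\label{weighted theorem}
Let $M$ be arbitrary and let $\bar q_n\le q<\infty$. Given numbers $c_z\in[h^{10n},h^{-1}]$ for $z\in\cZ$, define
\[
\Gamma:=\sup_{\tau\in[-1,2],\ x\in M}\ \sum_{z\,:\,d(\pi\Phi_\tau z,x)\le\nu}c_z .
\]
Then, for all $f\in L^2_h$ with $\|f\|_2\le1$,
\[
\int_0^1\|V(\tau)f\|_{q}^q\,\ud\tau\lesssim \kappa^{-C}h^{-q\alpha(q)-1}\,\Gamma^{q/2-1}\sum_{z\in\cZ}c_z^{1-q/2}\|\chi_zf\|_2^q+O(h^\infty).
\]
\end{theorem}

This is a weighted, phase space form of the refined decoupling inequality of Guth, Iosevich, Ou and Wang \cite{GIOW}, which was found independently by Du and Zhang. A variable coefficient version of that inequality is due to Iosevich, Liu and Xi \cite{ILX}. Since the present formulation is different, a direct proof is given in \S\ref{weighted section}. The main new step is the construction in \S\ref{Strichartz section} of weights for which $\Gamma$ is essentially $h^{1/2}$, while the sum on the right is essentially bounded on average in time.

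\section{A proof of the weighted inequality}\label{weighted section}

\subsection{An overview of the proof}

The wave packets are arranged in a tree with $N$ generations. The packets in one branch are studied on a small box which travels with them. On this box the equation is a small perturbation of the free equation, and Euclidean decoupling separates the branch into its children. This way of freezing coefficients and iterating is that of Beltran, Hickman and Sogge \cite{BHS}, and has its roots in \cite{PS}. The Euclidean input is as follows; part ii) is used only in \S\ref{Strichartz section}.

\begin{theorem}[{Bourgain--Demeter \cite[Theorems 1.1 and 2.2]{BD}}]\label{BD theorem}
Let $\varepsilon>0$.
\begin{enumerate}[i)]
\item Let $\{\eta_j\}\subset\R^n$ be a bounded family with $O(1)$ members in each ball of radius $\kappa$. Suppose that $G_j\colon\R^{1+n}\to\mathbb C$ has Fourier support in $\{(\eta_0,\eta):|\eta-\eta_j|\lesssim\kappa,\ |\eta_0+|\eta|^2|\lesssim\kappa^2\}$. Then, for $q\ge\bar q_n$,
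\[
\Big\|\sum_jG_j\Big\|_q\lesssim_\varepsilon\kappa^{-\alpha(q)-\varepsilon}\Big(\sum_j\|G_j\|_q^2\Big)^{1/2}.
\]
\item If $L\ge1$ and the numbers $y_j\in[-L,L]$ are $1$-separated, then
\[
\frac1L\int_{-L}^L\int_{-1}^1\Big|\sum_jb_je^{i(sy_j+ty_j^2)}\Big|^6\ud t\,\ud s\lesssim_\varepsilon L^\varepsilon\Big(\sum_j|b_j|^2\Big)^3 .
\]
\end{enumerate}
\end{theorem}

\subsection{Basic properties of the wave packets}

Terms of size $O(h^\infty)$ are called \emph{negligible}. The symbols $a_z$ lie in a class $S_\delta$ with $\delta<1/2$. The symbolic calculus and Egorov's theorem (see \cite{Zworski}) therefore give the following facts, uniformly for $z,z'\in\cZ$ and $|\tau|\le4$. For $E\subseteq\cZ$ write
\[
\mass(E;f):=\sum_{z\in E}\|\chi_zf\|_2^2 .
\]
\begin{itemize}
\item[P1)] One has $\mass(\cZ;f)\lesssim\|f\|_2^2$ and $\|\sum_{z\in E}\chi_zf\|_2^2\lesssim \mass(E;f)+O(h^\infty)\|f\|_2^2$. On $L^2_h$ the operator $I-\sum_z\chi_z$ is negligible.
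\item[P2)] Up to a negligible operator, $V(\tau)\chi_zV(-\tau)$ has a symbol of the same class supported within $O(\nu)$ of $\Phi_\tau z$. In particular, $\chi_{z'}V(\tau)\chi_z$ is negligible unless $d(z',\Phi_\tau z)\lesssim\nu$.
\item[P3)] If $A$ is a classical pseudodifferential operator of order $m$ with principal symbol $a$, then $(h^mA-a(z))^k\chi_z$ and $\chi_z(h^mA-a(z))^k$ have norm $O_k(\nu^k)$ on $L^2$.
\end{itemize}
Suppose that an operator $\mathcal T$ has norm $O(1)$ on $L^2$, and that $\chi_z\mathcal T\chi_{z'}$ is negligible whenever $z\in E$ and $z'\notin E'$. Then P1) shows that
\begin{equation}\label{transfer}
\mass(E;\mathcal Tf)\lesssim\mass(E';f)+O(h^\infty)\|f\|_2^2\qquad\text{for }f\in L_h^2,
\end{equation}
because $f$ may be replaced by $\sum_{z'\in E'}\chi_{z'}f$ on the left.

\subsection{Approximation by free solutions}

Put $\cZ_N:=\cZ$. For $1\le j<N$ let $\cZ_j$ be a maximal $\kappa^j$-separated subset of $\cZ_{j+1}$, and give each point of $\cZ_{j+1}$ a nearest point of $\cZ_j$ as its parent. A \emph{cell} of generation $j$ is the set $B\subseteq\cZ$ of descendants of a point $z_B\in\cZ_j$. It lies within $2\kappa^j$ of $z_B$. If $j<N$, it is the disjoint union of its \emph{children}, which are cells of generation $j+1$. For $f$ as in Theorem~\ref{weighted theorem} write
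\[
u_B(\tau,\cdot):=\sum_{z\in B}V(\tau)\chi_zf .
\]

Fix a cell $B$ of generation $j<N$, and put $\theta:=\kappa^j$ and $T:=h\theta^{-2}\kappa^{-3}$. Since $\theta\ge h^{1/2}\kappa^{-3}$,
\begin{equation}\label{scales}
T\le\kappa^3,\qquad \theta T\le\nu\le\theta\kappa .
\end{equation}
Let $\tau_0\in[-1,2]$, and let $z_0=(x_0,\xi_0)$ lie within $O(\theta)$ of $\Phi_{\tau_0}z_B$. Take Fermi coordinates $y=(y_1,y')$, centred at $x_0$, along the geodesic determined by $z_0$. Then $g^{ik}(y)=\delta^{ik}+O(|y'|^2)$, and the trajectory passing through $z_0$ at time $\tau_0$ is $(2(\tau-\tau_0)\xi_0,\xi_0)$. Let $(y(\tau),\xi(\tau))$ be any trajectory which is within $O(\theta)$ of $z_0$ at time $\tau_0$. As the Hamilton field is Lipschitz,
\begin{equation}\label{trajectory}
\big(y(\tau)-2(\tau-\tau_0)\xi_0,\ \xi(\tau)\big)=\big(y(\tau_0),\xi(\tau_0)\big)+O(\theta T)\qquad\text{for }|\tau-\tau_0|\le2T.
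\end{equation}
Introduce the variables
\[
s:=\frac{\tau-\tau_0}{T},\qquad Y:=\frac{y-2(\tau-\tau_0)\xi_0}{\theta T}.
\]
The \emph{box} attached to $(\tau_0,z_0)$ is the set $\{|s|\le1,\ |Y|\le C_1\}$, where $C_1$ is a large constant. Let $\psi(s,Y)$ be a fixed smooth function which equals $1$ on the box and is supported in its double.

\begin{lemma}\label{box lemma}
For $q\ge\bar q_n$ and $\varepsilon>0$,
\[
\|\psi u_B\|_{L^q(\R\times M)}\lesssim_\varepsilon\kappa^{-\alpha(q)-\varepsilon}\Big(\sum_{B'}\|\psi u_{B'}\|_{L^q(\R\times M)}^2\Big)^{1/2}+O(h^\infty),
\]
where the sum is over the children of $B$.
\end{lemma}

\begin{proof}
Write $\Phi_{\tau_0}z_{B'}=(y_{B'},\xi_{B'})$ and $\eta_{B'}:=(\xi_{B'}-\xi_0)/\theta=O(1)$. By P2), \eqref{scales} and \eqref{trajectory}, the function $\psi u_{B'}$ is negligible unless $|y_{B'}|\lesssim\theta\kappa$. Discard the other children. The points $(y_{B'},\xi_{B'})$ are separated by $\gtrsim\theta\kappa$, so each ball of radius $\kappa$ contains $O(1)$ of the remaining $\eta_{B'}$.

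Put $\hbar:=h/(\theta^2T)=\kappa^3$ and define $w_{B'}$ by
\[
u_{B'}=e^{i(\langle y,\xi_0\rangle-(\tau-\tau_0)|\xi_0|^2)/h}\,w_{B'}(s,Y).
\]
Under this substitution $hD_y$ becomes $\xi_0+\theta\hbar D_Y$, and $hD_\tau+|hD_y|^2$ becomes $\theta^2\mathcal L$, where $\mathcal L:=\hbar D_s+|\hbar D_Y|^2$. By P2) and \eqref{trajectory}, the $\hbar$-Fourier transform of $\psi w_{B'}$ is negligible outside $\{|\eta-\eta_{B'}|\lesssim\kappa\}$. The same is true if $\psi$ is replaced by any other fixed cutoff.

The equation $(hD_\tau-h^2\Delta)u_{B'}=0$ takes the form
\[
(\mathcal L+\hbar\mathcal R)w_{B'}=0 ,
\]
where $\mathcal R$ is a polynomial in $\hbar D_Y$ whose coefficients are bounded in $C^\infty$ near $\operatorname{supp}\psi$. Indeed, as functions of $(s,Y)$ the coefficients $\theta^{-2}(g^{ik}-\delta^{ik})$ are $O(T^2)$ in $C^\infty$, and the first order part of $\Delta$ carries the factor $h/\theta^2=\hbar T$.

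It follows by induction that $\mathcal L^k(\psi w_{B'})=\hbar^k\mathcal R_kw_{B'}$, where $\mathcal R_0:=\psi$ and $\mathcal R_{k+1}:=\hbar^{-1}[\mathcal L,\mathcal R_k]-\mathcal R_k\mathcal R$. Each $\mathcal R_k$ is a polynomial in $\hbar D_Y$ whose coefficients are bounded in $C^\infty$ and supported in $\operatorname{supp}\psi$. In view of the localisation in $\eta$,
\[
\|\mathcal L^k(\psi w_{B'})\|_2\lesssim_k\kappa^{3k}h^{-C_2},
\]
with $C_2$ independent of $k$. Hence the $\hbar$-Fourier transform of $\psi w_{B'}$ is also negligible where $|\eta_0+|\eta|^2|\ge\kappa^2$. These errors are negligible in $L^q$ as well as in $L^2$, since each Sobolev norm of $\psi w_{B'}$ is bounded by a power of $1/h$. Now apply Theorem~\ref{BD theorem} i).
\end{proof}

\subsection{Proof of Theorem~\ref{weighted theorem}}

For each cell put
\[
W_B(\tau,x):=\sum_{z\in B}c_z\big(1+\nu^{-1}d(x,\pi\Phi_\tau z)\big)^{-n-1}.
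\]
For $\tau\in[-1,2]$ one has $h^{12n}\lesssim W_B\lesssim\Gamma$, and $W_B$ is the sum of the $W_{B'}$ over the children of $B$. Let $I_j:=[-j/N,1+j/N]$. It is claimed that, for a cell $B$ of generation $j<N$,
\begin{equation}\label{one step}
\int_{I_j\times M}|u_B|^qW_B^{1-q/2}\lesssim\kappa^{-q\alpha(q)-1/N}\sum_{B'}\int_{I_{j+1}\times M}|u_{B'}|^qW_{B'}^{1-q/2}+O(h^\infty).
\end{equation}

To prove this, let $\tau_0$ run over $T\Z\cap I_j$. For each $\tau_0$, let $x_0$ run over a maximal $\theta T$-separated subset of the ball about $\pi\Phi_{\tau_0}z_B$ whose radius is a large multiple of $\theta$. Choose a point $z_0$ above each $x_0$, within $O(\theta)$ of $\Phi_{\tau_0}z_B$. If $C_1$ is large, then by \eqref{trajectory} the resulting boxes cover the part of $I_j\times M$ where $u_B$ is not negligible. By \eqref{trajectory} again, their doubles have bounded overlap. They are contained in $I_{j+1}\times M$.

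By \eqref{scales} and \eqref{trajectory}, each $W_{B'}$ is comparable to a constant $\bar W_{B'}$ on a given doubled box. H\"older's inequality gives
\[
\Big(\sum_{B'}\|\psi u_{B'}\|_q^2\Big)^{q/2}\le\Big(\sum_{B'}\bar W_{B'}\Big)^{q/2-1}\sum_{B'}\|\psi u_{B'}\|_q^q\,\bar W_{B'}^{1-q/2}.
\]
Combining this with Lemma~\ref{box lemma} and summing over the boxes yields \eqref{one step}.

There are $O(\kappa^{-2n})$ cells of the first generation, so
\[
\int_0^1\|V(\tau)f\|_q^q\,\ud\tau\lesssim\kappa^{-2nq}\,\Gamma^{q/2-1}\sum_{B\text{ of generation }1}\int_{I_1\times M}|u_B|^qW_B^{1-q/2}+O(h^\infty).
\]
Applying \eqref{one step} $N-1$ times costs at most a constant times $\kappa^{-1}\nu^{-q\alpha(q)}$ and leads to the cells $\{z\}$. By P2), one has $W_{\{z\}}\sim c_z$ wherever $u_{\{z\}}$ is not negligible. By P2) and Bernstein's inequality,
\[
\|u_{\{z\}}(\tau,\cdot)\|_q^q\lesssim(\nu/h)^{nq/2-n}\|\chi_zf\|_2^q+O(h^\infty).
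\]
Finally, $nq/2-n=q\alpha(q)+2$, and so $\nu^{-q\alpha(q)}(\nu/h)^{nq/2-n}=\kappa^{-4}h^{-q\alpha(q)-1}$. This completes the proof. \qed

\section{Proof of the Strichartz estimates}\label{Strichartz section}

From now on H1) and H2) are assumed. The set $\cZ$ will be partitioned into \emph{slabs}, which are neighbourhoods of pieces of $K$-orbits on which the form $\xi\,\ud x$ almost vanishes. The argument rests on two facts. First, a geodesic spends time at most about $h^{1/2}$ in the slabs which lie over a given small ball. Second, the mass of a solution in a slab satisfies a reverse H\"older inequality in time. The second fact holds because only highest weights close to a common ray interact inside a slab, and along a ray $F$ is a quadratic polynomial.

\subsection{Slabs}

Write the principal symbol of $A_X$ as $\langle J(z),X\rangle$, where $J\colon T^*M\setminus0\to\fk$ is homogeneous of degree $1$. By Egorov's theorem, $K$ acts smoothly on $T^*M\setminus0$, with $\exp X$ acting as the time one Hamiltonian flow of $\langle J,X\rangle$. Moreover, $J(\gamma\cdot z)=\Ad_\gamma J(z)$ for $\gamma\in K$, and the analogue of P2) holds for $U(\gamma)$. The action preserves $p$ and commutes with $\Phi_\tau$, and $J\circ\Phi_\tau=J$. The distance $d$ on $T^*M\setminus 0$ is taken to be $K$-invariant.

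Put $\mu:=\nu/\kappa=h^{1/2}\kappa^{-3}$. For $z$ near $\Omega$ and a constant $R\ge1$ define
\begin{align*}
\cN(z)&:=\{X\in\fk:|X|\le\kappa,\ |\langle J(z),X\rangle|\le\mu,\ |[J(z),X]|\le\mu\},\\
\Sigma_R(z)&:=\{z':d(z',\exp X\cdot z)\le R\mu\text{ for some }X\in R\,\cN(z)\}.
\end{align*}
The set $\cN(z)$ is a symmetric convex body.

\begin{lemma}\label{slab lemma}
Fix $R\ge1$ and let $h$ be small.
\begin{enumerate}[i)]
\item If $z'\in\Sigma_R(z)$, then $|p(z')-p(z)|\lesssim\mu$, $z\in\Sigma_{2R}(z')$ and $\Sigma_R(z')\subseteq\Sigma_{4R}(z)$. Moreover, $\Phi_\tau z'\in\Sigma_{O(R)}(\Phi_\tau z)$ for $|\tau|\le4$.
\item Call a set $E$ \emph{separated} if $z_1\notin\Sigma_1(z_2)$ for all distinct $z_1,z_2\in E$. A separated subset of $\Sigma_R(z)$ has $O_R(1)$ elements.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta:=J(z)$. For small $X$,
\begin{equation}\label{Ad}
|\Ad_{\exp X}\zeta-\zeta|\sim|[X,\zeta]| .
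\end{equation}
Thus $z'\in\Sigma_R(z)$ implies $|J(z')-\zeta|\lesssim\mu$. Since the elements of $\cN(z)$ and $\cN(z')$ have length at most $\kappa$, each of these sets is then contained in the double of the other.

Next, if $X$ and $Y$ lie in a bounded dilate of $\cN(z)$, then
\begin{equation}\label{BCH}
\log(\exp X\exp Y)\in X+Y+O(\kappa)\,\cN(z).
\end{equation}
Indeed, the remainder in the Campbell--Hausdorff formula is a convergent series of brackets $[X,Z]$ and $[Y,Z]$, where $Z$ is a Lie monomial in $X$ and $Y$. Its length is $O(\kappa^2)$. Its inner product with $\zeta$ is $O(\kappa\mu)$, because $\langle\zeta,[X,Z]\rangle=\langle[\zeta,X],Z\rangle$. Its bracket with $\zeta$ is $O(\kappa\mu)$, because $\ad\zeta$ is a derivation.

Part i) follows from these two observations, the invariance of $d$ and $p$, and the fact that $\Phi_\tau$ is Lipschitz, commutes with $K$ and preserves $J$.

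For ii), write the points as $z_i=\exp X_i\cdot z_i'$ with $X_i\in R\,\cN(z)$ and $d(z_i',z)\le R\mu$. If there are sufficiently many points, then two of them satisfy $X_i-X_j\in\frac14\cN(z)$ and $d(z_i',z_j')\le\mu$. By \eqref{BCH}, $\log(\exp X_i\exp(-X_j))\in\frac12\cN(z)\subseteq\cN(z_j)$. Hence $z_i\in\Sigma_1(z_j)$.
\end{proof}

Choose a maximal separated subset $\{z_\Sigma\}$ of $\cZ$. By Lemma~\ref{slab lemma} i), $\cZ$ can be partitioned into sets $\Sigma\subseteq\Sigma_2(z_\Sigma)$. These are the \emph{slabs}. Let $\Sigma^*:=\cZ\cap\Sigma_{R_0}(z_\Sigma)$, where the constant $R_0$ will be fixed in the proof of Lemma~\ref{orthogonality lemma}. By Lemma~\ref{slab lemma}, the sets $\Sigma^*$ have bounded overlap.

\subsection{The slabs over a point}

The next lemma replaces any analysis of caustics. It is proved by Yomdin's method for the quantitative Sard theorem \cite{YC}.

\begin{lemma}\label{Sard lemma}
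Fix $R\ge1$. For all $z\in\Omega$ and $x\in M$,
\[
\big|\{\tau\in[-4,4]:\pi\Sigma_R(\Phi_\tau z)\cap B(x,\mu)\ne\emptyset\}\big|\lesssim\mu/\kappa .
\]
\end{lemma}

\begin{proof}
Let $I$ be an interval of length $\kappa$ which meets this set. It suffices to show that the intersection has measure $O(\mu)$. For $|X|\le R\kappa$ and $\tau\in I$, write
\[
\exp X\cdot\Phi_\tau z=(G(X,\tau),\Xi(X,\tau))
\]
in normal coordinates centred at $x$, and let $\zeta:=J(z)$. By Euler's identity, the form $\xi\,\ud x$ takes the value $2p$ on the Hamilton field of $p$, and the value $\langle J,Y\rangle$ on that of $\langle J,Y\rangle$. Hence
\begin{equation}\label{Liouville}
\begin{split}
\langle\Xi,\ud G\rangle&=2p(z)\,\ud\tau+\Big\langle\zeta,\frac{1-e^{-\ad X}}{\ad X}\,\ud X\Big\rangle\\
&=2p(z)\,\ud\tau+\langle\zeta,\ud X\rangle+O(|[\zeta,X]|\,|\ud X|).
\end{split}
\end{equation}

Let $\widetilde G$ be a Taylor polynomial of $G$ of degree $N$, so that $\|G-\widetilde G\|_{C^1}\lesssim\kappa^N\le\mu$. For a suitable constant $C_3$, each $\tau\in I$ in the set under consideration lies in the projection of
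\[
\mathcal V:=\{(X,\tau)\in R\,\cN(z)\times I:|\widetilde G(X,\tau)|\le C_3\mu\}.
\]
This is a semialgebraic set of bounded complexity. It therefore has $O(1)$ connected components, and any two points of a component are joined inside it by a semialgebraic path of bounded complexity (see \cite[Chapter 4]{YC}).

Such a path splits into $O(1)$ arcs on which the coordinates of $X$, $\tau$ and $\widetilde G$ are monotone. So it has length $O(\kappa)$, and the total variation of $G$ along it is $O(\mu)$. Moreover, $\langle\zeta,X\rangle$ and $[\zeta,X]$ are $O(\mu)$ on $\mathcal V$. Integrating \eqref{Liouville} along the path shows that $\tau$ varies by $O(\mu)$ on each component.
\end{proof}

For $\tau_0\in[-1,2]$ and $x\in M$, let $\mathfrak S(\tau_0,x)$ be the family of slabs which contain a point $z$ with $d(\pi\Phi_{\tau_0}z,x)\le\nu$.

\begin{lemma}\label{spreading lemma}
If $v\in L^2_h$ lies in a single isotypic component, then
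\[
\sum_{\Sigma\in\mathfrak S(\tau_0,x)}\mass(\Sigma^*;v)\lesssim(\mu/\kappa)\|v\|_2^2 .
\]
\end{lemma}

\begin{proof}
Let $E$ be the union of these sets $\Sigma^*$. By bounded overlap it suffices to estimate $\mass(E;v)$. If $\Lambda$ is the highest weight of the component, then $\|V(\tau)v-e^{-ih\tau F(\Lambda)}v\|_2\lesssim h\|v\|_2$ for $\tau\in[0,1]$, by H2). Hence, by P2) and \eqref{transfer},
\[
\mass(E;v)\lesssim\mass(E;V(\tau)v)+h^2\|v\|_2^2\lesssim\mass(E_\tau;v)+h^2\|v\|_2^2,
\]
where $E_\tau:=\{z\in\cZ:d(\Phi_\tau z,E)\le\mu\}$. If $z\in E_\tau$, then Lemma~\ref{slab lemma} i) shows that $\pi\Sigma_R(\Phi_{\tau+\tau_0}z)$ meets $B(x,\mu)$, for a fixed constant $R$. By Lemma~\ref{Sard lemma}, a given $z$ therefore belongs to $E_\tau$ only for $\tau$ in a set of measure $O(\mu/\kappa)$. Integrate over $\tau\in[0,1]$ and use P1).
\end{proof}

\subsection{Orthogonality of rays inside a slab}

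Weights are understood to be joint eigenvalues of the operators $A_X$, $X\in\ft$. Let $\ft_+$ be the closed dominant chamber and $\rho_K$ the half sum of the positive roots. Every highest weight $\Lambda$ which occurs in $L^2_h$ satisfies
\begin{equation}\label{size}
|\Lambda|\sim h^{-1},\qquad H_2(\Lambda)\sim h^{-2}.
\end{equation}
Here the upper bound on $|\Lambda|$ follows by applying $\|A_Xv\|_2\lesssim|X|\|v\|_{H^1}$ to a highest weight vector. The other bounds then follow from H2).

Let $\omega$ run over a maximal $h\kappa^{-2}$-separated set of unit vectors in $\ft_+$. Take the indicator function of the $2h\kappa^{-2}$-neighbourhood of the adjoint orbit of $\omega$, convolve it with a radial mollifier of radius $h\kappa^{-2}/2$, and call the result $\psi_\omega$. The distance between the orbits of two points of $\ft_+$ equals the distance between the points. So the $\psi_\omega$ have boundedly overlapping supports, and $\sum_\omega\psi_\omega^2\ge1$ on the unit sphere of $\fk$. Define $\Ad$-invariant functions on $\fk$ by
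\[
m_\omega(\zeta):=\beta(h|\zeta|)\,\psi_\omega(\zeta/|\zeta|)\Big(\sum_{\omega'}\psi_{\omega'}(\zeta/|\zeta|)^2\Big)^{-1/2},
\]
where $\beta\in C_c^\infty((0,\infty))$ equals $1$ on a large interval.

Let $\cM_\omega$ be the operator which acts on the isotypic component of highest weight $\Lambda$ as multiplication by $m_\omega(\Lambda+\rho_K)$. By \eqref{size}, $\sum_\omega\cM_\omega^2=I$ on $L^2_h$. Furthermore, $m_\omega(\Lambda+\rho_K)=0$ unless $\Lambda$ lies within $O(\kappa^{-2})$ of the ray $\R_+\omega$.

\begin{lemma}\label{orthogonality lemma}
If $R_0$ is large enough, then for every slab $\Sigma$ and every $v\in L^2_h$,
\[
\mass(\Sigma;v)\lesssim\sum_\omega\mass(\Sigma^*;\cM_\omega v)+O(h^\infty)\|v\|_2^2 .
\]
\end{lemma}

\begin{proof}
Let $m:=\sum_\omega\pm m_\omega$ and $\cM:=\sum_\omega\pm\cM_\omega$, with independent random signs. Then $\|\cM\|\lesssim1$. It will be shown that, for some constant $R_1\ge1$ and uniformly in the signs,
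\begin{equation}\label{locality}
\chi_z\cM\chi_{z'}\text{ is negligible unless }z\in\Sigma_{R_1}(z').
\end{equation}
Granting this, take $R_0:=8R_1$. Since $v=\mathbb E\,\cM^2v$, Lemma~\ref{slab lemma} i) and \eqref{transfer} give, up to negligible terms,
\[
\mass(\Sigma;v)\le\mathbb E\,\mass(\Sigma;\cM^2v)\lesssim\mathbb E\,\mass(\Sigma^*;\cM v)=\sum_\omega\mass(\Sigma^*;\cM_\omega v).
\]

To prove \eqref{locality}, put $\zeta:=J(z')$. For a unit vector $Y\in\fk$ write
\[
\langle J(z)-\zeta,Y\rangle=\big(hA_Y-\langle\zeta,Y\rangle\big)-\big(hA_Y-\langle J(z),Y\rangle\big).
\]
As $\cM$ commutes with $A_Y$, the binomial theorem and P3) give
\[
|\langle J(z)-\zeta,Y\rangle|^k\,\|\chi_z\cM\chi_{z'}\|\lesssim_k\nu^k .
\]
One may therefore assume that
\begin{equation}\label{close moments}
|J(z)-\zeta|\le\mu .
\end{equation}

Kirillov's character formula \cite{Kirillov} states that the irreducible representation $\pi_\Lambda$ of highest weight $\Lambda$ satisfies
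\[
j(X)\operatorname{tr}\pi_\Lambda(\exp X)=\dim\pi_\Lambda\int_Ke^{-i\langle\Ad_\gamma(\Lambda+\rho_K),X\rangle}\,\ud\gamma ,
\]
where $j$ is a smooth, bounded, invariant function on $\fk$ which does not depend on $\Lambda$. Write $m(\cdot)=\int_\fk\check m(X)e^{-i\langle\cdot,X\rangle}\,\ud X$. Then
\begin{equation}\label{wrapping}
\cM=\int_\fk\check m(X)\,j(X)\,U(\exp X)\,\ud X .
\end{equation}
Indeed, the right-hand side acts on each irreducible subspace as a scalar, and taking the trace shows that this scalar is $m(\Lambda+\rho_K)$. (This is the wrapping construction of Dooley and Wildberger \cite{DW}.)

Let $\mathcal E$ be the Euler vector field on $\fk$. When $\mathcal E$ is applied to $m$ it falls only on the factor $\beta$. So the derivatives of order $l$ of $\mathcal E^km$ are $O(\kappa^{2l})$, and
\[
|\mathcal E^k\check m(X)|\lesssim_{k,l}h^{-\dim K}(1+\kappa^{-2}|X|)^{-l}\qquad\text{for all }k,l\ge0 .
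\]
Fix $\phi\in C_c^\infty((-1,1))$ equal to $1$ on $[-1/2,1/2]$. By the last estimate, inserting the factor $\phi(|X|/\kappa)$ into \eqref{wrapping} causes a negligible error.

Next put $\varphi(X):=\langle\zeta,X\rangle/h$ and
\[
\mathcal B(X):=e^{i\varphi(X)}U(\exp X)\chi_{z'}=e^{-i(A_X-\varphi(X))}\chi_{z'} .
\]
The exponent is linear in $X$, so P3) gives $\|\mathcal E^k\mathcal B(X)\|\lesssim_k(\nu/h)^k$ for $|X|\le1$. Consider
\[
\int_\fk e^{-i\varphi(X)}\,\check m(X)j(X)\phi(|X|/\kappa)\big(1-\phi(\langle\zeta,X\rangle/\mu)\big)\,\mathcal B(X)\,\ud X .
\]
Here $\mathcal E\varphi=\varphi$, and $|\varphi|\ge\mu/2h$ on the support of the integrand. The two cutoffs remain bounded under repeated application of $\mathcal E$. Integrating by parts $k$ times with the operator $i\varphi^{-1}\mathcal E$ shows that the integral has norm $O_k(h^{-\dim K}(\nu/\mu)^k)$. It is therefore negligible.

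Consequently only those $X$ with $|X|\le\kappa$ and $|\langle\zeta,X\rangle|\le\mu$ contribute to $\chi_z\cM\chi_{z'}$. By Egorov's theorem, their contribution is negligible unless one of them satisfies $d(z,\exp X\cdot z')\lesssim\nu$. In that case $|\Ad_{\exp X}\zeta-\zeta|\lesssim\mu$ by \eqref{close moments}, and so $|[\zeta,X]|\lesssim\mu$ by \eqref{Ad}. This proves \eqref{locality}.
\end{proof}

\subsection{Exponential sums along a ray}

On Zoll manifolds the Strichartz problem is related to the one-dimensional periodic problem through the explicit form of the spectrum \cite{BGT04, Herr, HSZoll}. Here a similar relation comes from homogeneity alone. The ray in the next lemma may be irrational.

\begin{lemma}\label{ray lemma}
Let $\mathcal A$ be a set of weights which satisfy \eqref{size} and lie within $O(\kappa^{-2})$ of a ray from the origin. Suppose that $F$ varies by $O(\mu h^{-2})$ on $\mathcal A$. Then, for any vectors $b_\Lambda$ in a Hilbert space $\mathcal H$,
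\[
\Big\|\sum_{\Lambda\in\mathcal A}e^{-itF(\Lambda)}b_\Lambda\Big\|_{L^6([-1,1];\mathcal H)}\lesssim\kappa^{-C}\Big(\sum_{\Lambda\in\mathcal A}\|b_\Lambda\|^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Fix $\Lambda_0\in\mathcal A$. By Euler's identity and \eqref{size}, the vector $\Lambda_0$ makes an angle $\gtrsim1$ with the hyperplane $\ker\ud H_2(\Lambda_0)$. Each $\Lambda\in\mathcal A$ can thus be written uniquely as
\[
\Lambda=(1+hy_\Lambda)\Lambda_0+\eta_\Lambda,\qquad\eta_\Lambda\in\ker\ud H_2(\Lambda_0),
\]
and one has $1+hy_\Lambda\sim1$ and $|\eta_\Lambda|\lesssim\kappa^{-2}$. By homogeneity and Taylor's theorem,
\begin{equation}\label{quadratic}
F(\Lambda)=F(\Lambda_0)+a_1y_\Lambda+a_2y_\Lambda^2+O(\kappa^{-4}),
\end{equation}
where $a_2=h^2H_2(\Lambda_0)\sim1$ and $a_1=2a_2/h+O(1)$. Since $a_1+a_2y_\Lambda\sim1/h$, the hypothesis on $F$ gives $|y_\Lambda|\le L$ for some $L\sim\mu/h=h^{-1/2}\kappa^{-3}$.

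Majorise the indicator function of $[-1,1]$ by a non-negative integrable function with Fourier support in $[-1,1]$, and expand the sixth power of the norm. The result is at most a constant times the sum of $\prod_i\|b_{\Lambda_i}\|$ over all $(\Lambda_1,\dots,\Lambda_6)\in\mathcal A^6$ with
\[
\Big|\sum_i\pm F(\Lambda_i)\Big|\le1 .
\]
Here and below the first three signs are $+$ and the last three are $-$.

For such a tuple, \eqref{quadratic} gives $|\sum\pm y_{\Lambda_i}|\lesssim hL^2\sim\kappa^{-6}$, and hence $|\sum\pm\Lambda_i|\lesssim\kappa^{-6}$. As $\sum\pm\Lambda_i$ lies in the weight lattice, it takes $O(\kappa^{-C})$ values. Each value determines $\sum\pm y_{\Lambda_i}$ exactly. By \eqref{quadratic}, it then determines $\sum\pm y_{\Lambda_i}^2$ up to $O(\kappa^{-4})$.

At the cost of a factor $\kappa^{-C}$, one may therefore restrict to tuples for which $\sum\pm y_{\Lambda_i}$ lies in a given interval of length $1/L$ and $\sum\pm y^2_{\Lambda_i}$ lies in a given interval of length $1$. Majorising the indicator functions of these intervals as before, the restricted sum is at most a constant times
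\[
\frac1L\int_{-L}^L\int_{-1}^1\Big|\sum_{\Lambda\in\mathcal A}\|b_\Lambda\|e^{i(sy_\Lambda+ty_\Lambda^2)}\Big|^6\ud t\,\ud s .
\]
The weights for which $y_\Lambda$ lies in a given unit interval are lattice points in a ball of radius $O(\kappa^{-2})$. So $\mathcal A$ splits into $O(\kappa^{-C})$ sets on each of which the $y_\Lambda$ are $1$-separated. Theorem~\ref{BD theorem} ii) completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{general theorem}}

Let $f\in L^2_h$ with $\|f\|_2=1$, and put $u(t):=e^{it\Delta}f$. It suffices to show that
\begin{equation}\label{goal}
\|u\|_{L^q([0,1]\times M)}\lesssim\kappa^{-C}h^{-s(q)}\qquad\text{for }\bar q_n\le q\le6 .
\end{equation}
The other values of $q$ follow by interpolation with the conservation of mass ($q=2$) and Bernstein's inequality ($q=\infty$). One then takes $N$ large and sums over dyadic $h$.

Let $f=\sum_\Lambda f_\Lambda$ be the isotypic decomposition. Let $Q$ be the operator which equals $\Delta+F(\Lambda)$ on the component of highest weight $\Lambda$. It is bounded by H2), and
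\begin{equation}\label{series}
u(t)=\sum_{l\ge0}\frac{(it)^l}{l!}\sum_\Lambda e^{-itF(\Lambda)}Q^lf_\Lambda .
\end{equation}
Define
\begin{gather*}
e_z(t):=\|\chi_zu(t)\|_2^2+h^{3n},\qquad S_\Sigma(t):=\sum_{z\in\Sigma}e_z(t),\\
\bar S_\Sigma:=h^{2n}+\sum_{l\ge0}\frac1{l!}\sum_\Lambda\mass(\Sigma^*;Q^lf_\Lambda).
\end{gather*}
Note that $\#\cZ\lesssim h^{-n}$. By P1), the bounded overlap of the $\Sigma^*$ and Lemma~\ref{spreading lemma},
\begin{equation}\label{S bar}
\sum_\Sigma\bar S_\Sigma\lesssim1,\qquad\sum_{\Sigma\in\mathfrak S(\tau_0,x)}\bar S_\Sigma\lesssim\mu/\kappa=h^{1/2}\kappa^{-4}.
\end{equation}

The reverse H\"older inequality mentioned at the start of this section is
\begin{equation}\label{reverse}
\|S_\Sigma\|_{L^3([-1,1])}\lesssim\kappa^{-C}\bar S_\Sigma .
\end{equation}
To prove it, regard $\mass(\Sigma^*;\cM_\omega u(t))$ as the squared norm of the vector $(\chi_z\cM_\omega u(t))_{z\in\Sigma^*}$ in $\ell^2(\Sigma^*;L^2(M))$, and substitute \eqref{series}. For $z\in\Sigma^*$ one has $p(z)=p(z_\Sigma)+O(\mu)$. So by H2), and by P3) with $A=-\Delta$, the contribution of $\Lambda$ is negligible unless $h^2F(\Lambda)=p(z_\Sigma)+O(\mu)$. Lemma~\ref{ray lemma} applies to the remaining weights with $m_\omega(\Lambda+\rho_K)\ne0$. Together with the triangle and Cauchy--Schwarz inequalities in $l$, it gives
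\begin{multline*}
\big\|\mass(\Sigma^*;\cM_\omega u(\cdot))\big\|_{L^3([-1,1])}\\
\lesssim\kappa^{-C}\sum_{l\ge0}\frac1{l!}\sum_\Lambda m_\omega(\Lambda+\rho_K)^2\,\mass(\Sigma^*;Q^lf_\Lambda)+O(h^\infty).
\end{multline*}
Summing over $\omega$ and using Lemma~\ref{orthogonality lemma} yields \eqref{reverse}.

For each $t\in[-1,1]$, apply Theorem~\ref{weighted theorem} to the datum $u(t)$ with the weights
\[
c_z:=e_z(t)\,\frac{\bar S_\Sigma}{S_\Sigma(t)}\qquad\text{for }z\in\Sigma .
\]
These satisfy $h^{5n}\lesssim c_z\lesssim1$ and $\sum_{z\in\Sigma}c_z=\bar S_\Sigma$. Hence $\Gamma\lesssim h^{1/2}\kappa^{-4}$ by \eqref{S bar}, while
\[
\sum_zc_z^{1-q/2}e_z(t)^{q/2}=\sum_\Sigma\bar S_\Sigma^{\,1-q/2}S_\Sigma(t)^{q/2}.
\]
As $q/2\le3$, the integral of the last sum over $[-1,1]$ is $O(\kappa^{-C})$, by \eqref{reverse} and \eqref{S bar}. Since $V(\tau)u(t)=u(t+h\tau)$, it follows that
\[
\int_0^1\|u(t)\|_q^q\,\ud t\le\int_{-1}^1\int_0^1\|V(\tau)u(t)\|_q^q\,\ud\tau\,\ud t\lesssim\kappa^{-C}h^{-q\alpha(q)-1+(q-2)/4}.
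\]
The exponent of $h$ equals $-q\,s(q)$, which proves \eqref{goal}. \qed

\begin{proof}[Proof (of Corollary~\ref{NLS corollary})]
Choose $q>2k\ge6$ with $s>\frac n2-\frac2q$. Theorem~\ref{general theorem} and Sobolev embedding give
\[
\|e^{it\Delta}f\|_{L^q([0,1];L^\infty(M))}\lesssim\|f\|_{H^s(M)}.
\]
The rest is the fixed point argument of \cite{BGT04}. Let $\mathcal X:=C([0,t_0];H^s)\cap L^q([0,t_0];L^\infty)$. The product estimate $\|vw\|_{H^s}\lesssim\|v\|_\infty\|w\|_{H^s}+\|v\|_{H^s}\|w\|_\infty$ gives
\[
\big\||v|^{2k}v-|w|^{2k}w\big\|_{L^1([0,t_0];H^s)}\lesssim t_0^{1-2k/q}\big(\|v\|_{\mathcal X}+\|w\|_{\mathcal X}\big)^{2k}\|v-w\|_{\mathcal X}.
\]
By Minkowski's inequality, the Duhamel map is a contraction on a ball in $\mathcal X$ once $t_0$ is small in terms of $\|f\|_{H^s}$. This gives existence, uniqueness in $\mathcal X$ and Lipschitz dependence on the data.
\end{proof}

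\section{Examples and sharpness}\label{examples section}

\subsection{Manifolds satisfying H1) and H2)}

If $K$ acts on $M$ by isometries, then H1) is clear. On a normal homogeneous space of $K$ the operator $-\Delta$ is the Casimir operator, so H2) holds with $F(\Lambda)=|\Lambda|^2+2\langle\Lambda,\rho_K\rangle$.

A Berger sphere is $S^{2m-1}\subset\mathbb C^m$ with the round metric rescaled along the Hopf fibres. Take $K$ to be the unitary group. The harmonic polynomials of bidegree $(a,b)$ form an isotypic component, and $a$ and $b$ are linear functions of its highest weight. The corresponding eigenvalue is $(a+b)(a+b+2m-2)+c(a-b)^2$ for a constant $c$, so H2) holds.

The remaining examples use a theorem of Weinstein \cite{Weinstein} and Colin de Verdi\`ere \cite{CdV79}. Let $A_0$ be a positive, self-adjoint, elliptic classical pseudodifferential operator of order $1$ with zero subprincipal symbol, all of whose bicharacteristics have period $2\pi$. Then there are a constant $\beta_0$ and a function $A$ of $A_0$ such that
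\begin{equation}\label{clusters}
\operatorname{spec}A\subseteq\Z\qquad\text{and}\qquad A_0-A-\beta_0\text{ is a classical operator of order }-1 .
\end{equation}
For a Zoll manifold with period $2\pi$, apply this to $A_0=\sqrt{1-\Delta}$. It gives H1) and H2) with $K=S^1$.

\begin{proof}[Proof (of Theorem~\ref{revolution theorem})]
By Theorem~\ref{general theorem} it suffices to verify H1) and H2). For $n=2$ this is due to Colin de Verdi\`ere \cite{CdV80}, and his construction extends as follows. After scaling the metric one may assume that $\max\varrho=1$. Use the coordinate $w:=\pm\sqrt{1-\varrho^2}$, with the sign of $\varrho'$. Then
\[
g=\frac{b(w)^2}{1-w^2}\,\ud w^2+(1-w^2)\,g_{S^{n-1}},\qquad b=w/\varrho' .
\]
The function $b$ is smooth and positive on $[-1,1]$, with $b(\pm1)=1$. At $w=0$ this follows from the non-degeneracy of the maximum, and at $w=\pm1$ from the smoothness of $g$. Write $b(w)=1+(1-w^2)b_1(w)$.

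For $E>0$ and $0\le c\le E$ define
\begin{align*}
I(E,c)&:=\sqrt c+\frac1\pi\int\big(E-c\varrho(r)^{-2}\big)_+^{1/2}\,\ud r\\
&\phantom{:}=\sqrt E+\frac{E-c}{\pi\sqrt E}\int_{-1}^1b_1\big(v\sqrt{1-c/E}\big)\sqrt{1-v^2}\,\ud v .
\end{align*}
Only the even part of $b_1$ contributes to the last integral. So $I$ is smooth up to the boundary of its domain, and it may be extended slightly beyond. Also
\[
\partial_EI=\frac1{2\pi\sqrt E}\int_{-1}^1b\big(v\sqrt{1-c/E}\big)\frac{\ud v}{\sqrt{1-v^2}}>0 .
\]
Thus $E=G(I,c)$ for a smooth function $G$ which satisfies $G(\lambda I,\lambda^2c)=\lambda^2G(I,c)$.

Let $\mathcal C=-\Delta_{S^{n-1}}$ be the Casimir operator for the action of $SO(n)$. It is a differential operator on $M$ which commutes with $\Delta$, and $0\le\mathcal C\le-\Delta$. Both operators have zero subprincipal symbol. By the joint functional calculus \cite{Strichartz, CdV80},
\[
A_0:=I(1-\Delta,\mathcal C)
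\]
is a positive elliptic operator of order $1$ with zero subprincipal symbol. Its principal symbol is $I(p,c)$, where $c$ now denotes the principal symbol of $\mathcal C$.

Each covector is tangent to a totally geodesic $2$-sphere of revolution, whose cotangent bundle is invariant under the flows of $p$ and $c$. There, in the region $0<c<p$, the function $I(p,c)$ is the sum of the angular and radial action variables. Its flow is therefore $2\pi$-periodic in this region, and by continuity everywhere. So \eqref{clusters} applies.

The operator $A$ commutes with $\Delta$ and with $SO(n)$. This gives H1) for $K=S^1\times SO(n)$. The highest weights which occur have the form $(\ell,m,0,\dots,0)$. On the corresponding component, for large $\ell$, one has $A_0=\ell+\beta_0+O(1/\ell)$ and $\mathcal C=m^2+(n-2)m$. Taylor expansion of $1-\Delta=G(A_0,\mathcal C)$ shows that the eigenvalues of $-\Delta$ on this component are
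\[
G(\ell,m^2)+\big[\beta_0\,\partial_1G(\ell,m^2)+(n-2)m\,\partial_2G(\ell,m^2)\big]+O(1).
\]
The first term and the bracket are smooth and homogeneous, of degrees $2$ and $1$, near the cone $|m|\le\ell$. Extending them to $\ft\setminus\{0\}$ gives H2).
\end{proof}

\subsection{Sharpness of the exponents}

The two examples below are standard; compare \cite{Sogge88, BGT04, HSZoll}.

\begin{proof}[Proof (of Proposition~\ref{sharpness proposition})]
Let $f$ be the kernel of $\beta(h\sqrt{-\Delta})$ with one variable fixed at $x_0$, where $\beta\in C_c^\infty((1/2,2))$ is non-negative and not identically zero. By the local Weyl law, $\|f\|_2\sim h^{-n/2}$ and $|e^{it\Delta}f(x_0)|\gtrsim h^{-n}$ for $0\le t\le h^2/4$. By Bernstein's inequality, $\|e^{it\Delta}f\|_q\gtrsim h^{-n+n/q}$ for these $t$. Hence \eqref{Str} forces $s\ge\alpha(q)$.

For the other condition it suffices to find, for each large integer $m$, an eigenfunction of frequency $\sim m$ which has half of its mass in a set of volume $O(m^{-(n-1)/2})$. By H\"older's inequality, the ratio of its $L^q$ and $L^2$ norms is then $\gtrsim m^{\sigma(q)}$. On a Berger sphere the $m$th power of a complex coordinate is such a function.

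On a simple sphere of revolution with $\max\varrho=\varrho(r_0)=1$, minimise the Rayleigh quotient over functions $v(r)(\vartheta_1+i\vartheta_2)^m$, where $\vartheta\in S^{n-1}$. This produces an eigenfunction. Normalise $v$ in $L^2(\varrho^{n-1}\ud r)$, so that the eigenvalue is
\[
\int\big(|v'|^2+m(m+n-2)\varrho^{-2}|v|^2\big)\varrho^{n-1}\,\ud r .
\]
Testing with a bump of width $m^{-1/2}$ at $r_0$ shows that this is at most $m(m+n-2)+O(m)$. Since $\varrho^{-2}-1\gtrsim(r-r_0)^2$, it follows that $\int(r-r_0)^2|v|^2\varrho^{n-1}\,\ud r\lesssim1/m$. The angular factor is concentrated within $O(m^{-1/2})$ of a great circle. So half of the mass lies within $O(m^{-1/2})$ of a closed geodesic, as required.
\end{proof}

\subsection{Some open problems}

The range $\bar q_n<q<6$ is not settled by Theorem~\ref{general theorem}. On Zoll manifolds the optimal exponent is the larger of $\alpha(q)$ and the exponent in Sogge's eigenfunction bounds \cite{Sogge88}; see \cite{HSZoll}. It is natural to ask whether the same upper bound holds under H1) and H2). The argument above uses the lattice structure of the spectrum only within frequency windows of length about $h^{-1/2}$, and this does not seem to be enough.

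It would also be of interest to reach the endpoint $s=\alpha(q)$ for $q>6$. Finally, ellipsoids with distinct axes have hyperbolic closed geodesics, near which the action variables are singular. They are not covered by the present results.

\end{document}
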